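\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}
\def\eps{\varepsilon}
\def\p{\mathfrak{p}}
\def\oo{\mathfrak{o}}
\def\m{\mathfrak{m}}
\def\nb{\bar{n}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hybrid subconvexity for triple products]{Averaged test vectors and hybrid subconvexity for triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

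\begin{abstract}
We prove a hybrid subconvex bound for the triple product of three cusp forms on $\GL_2$ over a number field. All three forms may vary, in all aspects, with arbitrary central characters and arbitrary joint ramification. This removes the hypotheses from a theorem of Hu, Michel and Nelson.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations of $\GL_2$ over a number field $\mathbf F$, whose central characters have trivial product. Let $Q=\prod_v Q_v$ be the analytic conductor of $\pi_1\times\pi_2\times\pi_3$. The convexity bound for the central value is
\[
L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll Q^{1/4+\eps},
\]
and the subconvexity problem asks for a smaller exponent.

With $\pi_2$ and $\pi_3$ fixed, subconvex bounds were obtained by Bernstein--Reznikov \cite{BR2} in the eigenvalue aspect, by Venkatesh \cite{Ven} and Woodbury \cite{Woo} for prime level, and by Hu \cite{Hu} for general level. The Weyl exponent has been reached in the eigenvalue aspect \cite{BJN} and for cubic level \cite{MZ}.

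When several of the representations vary, they may ramify at the same places, and the conductor may drop. The extreme case is that of quantum unique ergodicity (QUE), where $\pi_3$ is fixed, $\pi_1=\tilde\pi_2$ and $Q^{1/2}\asymp C(\pi_2\times\tilde\pi_2)$. Hu, Michel and Nelson \cite{HMN} measured the distance from that case by
\[
P:=\prod_v\frac{Q_v^{1/2}}{\max_{j=2,3}C_v(\pi_j\times\tilde\pi_j)},
\]
and proved in \cite[Theorem 1.3]{HMN} that, for some $\delta_0>0$,
\begin{equation}\label{eq:HMN}
L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll Q^{1/4+\eps}P^{-\delta_0}.
\end{equation}
An explicit version was given by Miao \cite{Miao}. The theorem of \cite{HMN} has three hypotheses:
\begin{itemize}
\item the conductors of $\pi_2$ and $\pi_3$ are coprime;
\item the central characters are trivial;
\item the archimedean components are bounded.
\end{itemize}
The first means that at every finite place one of the representations is unramified, so the local integr'll can be treated by Rankin--Selberg theory. The authors raised the problem of removing these hypotheses, and reduced it to a conjecture on local test vectors \cite[Conjecture 1.4]{HMN}.

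In this paper we remove all three (Theorem~\ref{thm:main} and Corollary~\ref{cor:HMN}). The resulting bound stays subconvex when the three representations are supercuspidal at one prime, with conductor exponents of nearly the same size (Example~\ref{ex:depth}).

The global argument has the outline of \cite{Ven,MV,HMN}: Cauchy--Schwarz, amplification, and decay of matrix coefficients. We add an average over a ball in the group, a device that Bernstein--Reznikov \cite{BR1} used in proving the convexity bound. After this average, the global estimate holds uniformly for all unit vectors, with no Sobolev norms. We therefore need only a lower bound for an \emph{average} of local triple product integrals (Theorem~\ref{thm:local}). When $\pi_2$ and $\pi_3$ are square-integrable, Schur orthogonality evaluates the average over the whole group, and the task is to locate its mass. We do so with the $\GL_2\times\GL_2$ functional equation, which turns out to control the trilinear form even when none of the three representations is induced.

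\subsection{Notation and setup}\label{sec:setup}

Implied constants depend only on $\mathbf F$ and $\eps$. In particular, they are uniform in the place. The value of $\eps>0$ may change from line to line. Global $L$-functions omit archimedean factors, and conductors are defined by the local Langlands correspondence. We put
\[
\vartheta:=\tfrac{7}{64},\qquad \delta:=\tfrac{1-2\vartheta}{6}=\tfrac{25}{192}.
\]
Local components of cuspidal representations are $\vartheta$-tempered \cite{BB}: each is tempered, or is a twist of $|.|^\sigma\boxplus|.|^{-\sigma}$ with $0<\sigma\le\vartheta$. For each place $v$, set
\begin{equation}\label{eq:TDR}
T_{j,v}:=C_v(\pi_j\times\tilde\pi_j)^{1/2},\qquad D_v:=T_{2,v}T_{3,v},\qquad R_v:=\max(Q_v^{1/4},D_v).
\end{equation}
We write $D$ and $R$ for the products over $v$. In local statements we drop the index $v$.

Now let $F$ be a completion of $\mathbf F$, let $B$ be a quaternion algebra over $F$, and put $G=B^\times/F^\times$. If $B$ is split, let $K$ be the standard maximal compact subgroup, and set $\|g\|=|y|$ for $g\in K\operatorname{diag}(y,1)K$ with $|y|\ge1$. Here $|.|$ is the normalized absolute value. We fix a Haar measure on $\PGL_2(F)$, with $\vol(K)=1$ if $F$ is non-archimedean. If $B$ is not split, set $K=G$ and $\|g\|=1$, and transfer the measure from $\PGL_2(F)$ using invariant differential forms. In all cases, the ball $\|g\|\le X$ has volume $O(X)$.

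By a \emph{local triple} we mean three irreducible unitary representations $\pi_j$ of $B^\times$ whose central characters $\omega_j$ have trivial product, and which are generic and $\vartheta$-tempered if $B$ is split. By uniqueness of trilinear forms \cite{Pra,Lok}, there is an invariant trilinear form $\ell$ on smooth vectors such that
\[
|\ell(v_1,v_2,v_3)|^2=\Bigl|\int_G\prod_{j=1}^3\langle gv_j,v_j\rangle\,dg\Bigr|.
\]
Summing over an orthonormal basis of $\pi_1$, we define
\[
h(v_2,v_3):=\sum_{v_1}|\ell(v_1,v_2,v_3)|^2=\sup_{\|v_1\|=1}|\ell(v_1,v_2,v_3)|^2.
\]
It satisfies $h(gv_2,gv_3)=h(v_2,v_3)$.

\subsection{Global estimates}

Our main result has no hypothesis on ramification.

\begin{theorem}\label{thm:main}
Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations of $\GL_2$ over $\mathbf F$ whose central characters have trivial product. Then
\[
L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll R^{1+\eps}(D/R)^{\delta},\qquad \delta=\tfrac{25}{192}.
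\]
\end{theorem}

Thus, if $D_v\le Q_v^{1/4}$ for every $v$, we save $(D/Q^{1/4})^\delta$ over the convexity bound. In the shape of \eqref{eq:HMN}, the theorem gives the following.

\begin{corollary}\label{cor:HMN}
Let $M:=\prod_v\min(T_{2,v},T_{3,v})$. For all $\pi_1,\pi_2,\pi_3$ as above,
\[
L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll Q^{1/4+\eps}\,M\,P^{-25/384}.
\]
\end{corollary}

\begin{proof}
By definition, $D=MQ^{1/4}P^{-1/2}$. Lemma~\ref{lem:TQ} below gives $R\ll MQ^{1/4}\ll Q^{1/2}$. Substitute into Theorem~\ref{thm:main}.
\end{proof}

Under the hypotheses of \cite{HMN} we have $M\ll1$. The same holds whenever $\pi_3$ is fixed. In that case we obtain subconvexity for arbitrary $\pi_1$ and $\pi_2$, unless both $C(\pi_1\times\tilde\pi_1)$ and $C(\pi_2\times\tilde\pi_2)$ have size $Q^{1/2+o(1)}$, as they do in the QUE case.

\begin{example}\label{ex:depth}
Let $f_j$ be classical newforms of bounded weight, trivial nebentypus and level $p^{c_j}$, with $c_1>\max(c_2,c_3,2)$. Put $c'=\lceil c_2/2\rceil+\lceil c_3/2\rceil$. Then $Q_p^{1/4}=p^{c_1}$ and $D_p\le p^{c'}\le p^{c_1}$, so
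\[
L(\tfrac12,f_1\times f_2\times f_3)\ll p^{(1+\eps)c_1-\delta(c_1-c')},
\]
uniformly in $p$ and the $c_j$. This is subconvex as soon as $c_1\ge(1+\eta)c'$ for a fixed $\eta>0$. It applies, for instance, to the levels $(p^3,p^2,p^2)$ as $p\to\infty$, and to $(2^{101n},2^{100n},2^{100n})$ as $n\to\infty$.
\end{example}

\begin{example}
Let $f_j$ be holomorphic eigenforms on $\SL_2(\mathbb Z)$ of weights $k_1\ge k_2\ge k_3$, with $k_1-k_2\ge2k_3$. Then $Q^{1/4}\asymp k_1(k_1-k_2)$ and $D\asymp k_2k_3$, so
\[
L(\tfrac12,f_1\times f_2\times f_3)\ll k_1^{1+\eps}(k_1-k_2)^{1-\delta}k_3^{\delta}.
\]
This is subconvex whenever $k_1-k_2\ge k_1^\eta k_3$ for a fixed $\eta>0$.
\end{example}

\begin{remark}
For $\pi_2,\pi_3$ fixed and $\pi_1$ of level $N$, with bounded archimedean components, we get $N^{1-25/192+\eps}$. This compares with $N^{1-1/12+\eps}$ in \cite{Hu}; the bounds of \cite{BJN,MZ} are stronger where they apply. Theorem~\ref{thm:main} gives no saving when $D\ge Q^{1/4}$ for every ordering of the three representations. That range includes the QUE case, and the case of three forms of the same prime level. We also do not treat Eisenstein $\pi_3$, which \cite{HMN} allows.
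\end{remark}

\subsection{Local estimates}

The local input holds at every place, including the dyadic and archimedean ones.

\begin{theorem}\label{thm:local}
For each local triple with $\ell\ne0$, there are smooth unit vectors $v_2\in\pi_2$, $v_3\in\pi_3$ and a number $1\le X\ll R^{1+\eps}/D$ such that
\[
\int_{\|g\|\le X}h(v_2,gv_3)\,dg\gg R^{-\eps}D^{-1}.
\]
If $F$ is non-archimedean, one may take $\eps=0$.
\end{theorem}

\begin{remark}
Dividing by the volume of the ball, we find unit vectors with $|\ell|^2\gg R^{-1-\eps}$. When $D\le Q^{1/4}$, this is the lower bound $Q^{-1/4}$ requested in part (1) of \cite[Conjecture 1.4]{HMN}, up to $R^\eps$ at archimedean places. We do not prove that conjecture as stated. Theorem~\ref{thm:local} takes its place in the global argument.
\end{remark}

\subsection{Reduction of the proof}\label{sec:reduction}

In proving Theorem~\ref{thm:main}, we may assume that the central value $L$ is nonzero. By \cite{HK}, the $\pi_j$ then transfer to a quaternion algebra $B$ over $\mathbf F$ on which the global trilinear period is nonzero. We keep the notation $\pi_j$ for the transfers. By Ichino's formula \cite{Ich}, each local form $\ell_v$ is nonzero.

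Let $S$ consist of the archimedean places, those dividing the different, and those with $R_v>1$. Then $c^{|S|}\ll R^\eps$ for each fixed $c$. At $v\notin S$, each $\pi_{j,v}$ is a twist of an unramified representation by Lemma~\ref{lem:TQ}, so it has a unique line of $K_v$-eigenvectors. We call a smooth factorizable unit vector \emph{standard} if its components outside $S$ lie on these lines.

\begin{proposition}\label{prop:global}
Let $\varphi_2\in\pi_2$ and $\varphi_3\in\pi_3$ be standard. Let $X_v\ge1$ for $v\in S$, and put $X=\prod_v X_v$. Then
\[
|L|\prod_{v\in S}\int_{\|g\|\le X_v}h_v(\varphi_{2,v},g\varphi_{3,v})\,dg\ll R^\eps X^{1-\delta+\eps}.
\]
\end{proposition}

With the vectors and radii of Theorem~\ref{thm:local}, this reads $|L|/D\ll R^\eps(R/D)^{1-\delta}$, which is Theorem~\ref{thm:main}. After local preliminaries in \S\ref{sec:prelim}, we prove Proposition~\ref{prop:global} in \S\ref{sec:global}. We then prove Theorem~\ref{thm:local} at finite places in \S\ref{sec:finite} and at infinite places in \S\ref{sec:infinite}.

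\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout this section $(\pi_1,\pi_2,\pi_3)$ is a local triple over $F$. If $F$ is non-archimedean, we write $\oo$, $\p=(\varpi)$ and $q$ for its ring of integers, maximal ideal and residue cardinality, and $c(\cdot)=\log_qC(\cdot)$ for conductor exponents. The additive character $\psi$ is unramified, or is the standard one if $F$ is archimedean. Set
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\nb(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $\m(X)$ be the supremum of $\int_{\|g\|\le X}h(v_2,gv_3)\,dg$ over smooth unit vectors $v_2,v_3$. None of $\m,Q,D,R$ changes if we interchange $\pi_2$ and $\pi_3$, or if we twist the $\pi_j$ by unitary characters with trivial product. We may therefore twist $\pi_2$ and $\pi_3$ freely, adjusting $\pi_1$ each time.

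\begin{lemma}\label{lem:box}
Let $B$ be split, let $\|v_2\|,\|v_3\|\ll1$, and let $\alpha,\beta\in F^\times$ satisfy $|\alpha\beta|\ge1$. For some $X\ll|\alpha\beta|$,
\[
\m(X)\gg\int_{|z|\le|\alpha|}\int_{|x|\le|\beta|}\int_{1/2\le|u|\le2}h\bigl(v_2,\nb(z)n(x)a(u)v_3\bigr)\,d^\times u\,dx\,dz.
\]
\end{lemma}

\begin{proof}
For $g=\nb(z)n(x)a(u)$ we have $dg\asymp d^\times u\,dx\,dz$. The element
\[
g':=a(\alpha)ga(\beta)=\nb(z/\alpha)a(\alpha\beta)n(x/\beta)a(u)
\]
has norm $O(|\alpha\beta|)$, and $h(v_2,gv_3)=h(a(\alpha)v_2,g'a(\beta)^{-1}v_3)$.
\end{proof}

\subsection{Conductors}

Let $\rho_j$ be the Langlands parameter of $\pi_j$. For non-archimedean $F$, with inertia group $I$ and upper ramification groups $I^u$, we have
\begin{equation}\label{eq:artin}
c(\rho)=\codim\bigl(\rho^I\cap\ker N\bigr)+\int_0^\infty\codim\rho^{I^u}\,du.
\end{equation}
The integral is the sum of the breaks of $\rho$. A representation is \emph{twist-minimal} if no twist has smaller conductor. If $\pi_j$ is twist-minimal, with conductor exponent $c$, then
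\begin{equation}\label{eq:T}
T_j=q^{\lceil c/2\rceil}\ \text{ if $\pi_j$ is supercuspidal},\qquad T_j=q^{c}\ \text{ otherwise};
\end{equation}
see \cite{BHK} for the first formula. For $F=\mathbb R$, let $\pm\nu_j$ be the difference of the two entries of the infinitesimal character of $\pi_j$. Thus $\nu_j^2$ is real, and $\nu_j=k-1$ for the discrete series of weight $k$. Then
\begin{equation}\label{eq:archQ}
T_j\asymp1+|\nu_j|,\qquad Q\asymp\prod_{\pm,\pm,\pm}(1+|{\pm}\nu_1\pm\nu_2\pm\nu_3|).
\end{equation}
For $F=\mathbb C$, each of $T_j$ and $Q$ is comparable to a product of two such expressions.

\begin{lemma}\label{lem:TQ}
We have $T_j^4\ll Q$ for each $j$, with implied constant $1$ if $F$ is non-archimedean.
\end{lemma}

\begin{proof}
Take $j=1$. In the archimedean case, use $\prod_\pm(1+|x\pm\nu_1|)\ge1+|\nu_1|$. Otherwise put $\rho=\rho_1\otimes\rho_2\otimes\rho_3$. If $N\ne0$ on $\rho_1$, then $T_1=q$ and $N$ has rank at least $4$ on $\rho$. If $N=0$ on $\rho_1$, let $H$ be $I$ or some $I^u$. The restriction of $\rho_1$ to $H$ is irreducible, or a sum of two distinct characters, or scalar. In each case $\codim\rho^H\ge2\codim(\rho_1\otimes\tilde\rho_1)^H$. Now apply \eqref{eq:artin}.
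\end{proof}

\begin{lemma}\label{lem:twist}
Suppose that $\pi_3$ is a principal series representation, and that $\pi_2$ is either a principal series representation or a twist of the Steinberg representation of a non-archimedean field. After twisting, we may assume that $\pi_3=|.|^\sigma\boxplus\chi'$ with $0\le\sigma\le\vartheta$, and that
\[
C(\chi')\asymp T_3,\qquad C(\pi_2)\asymp T_2,\qquad C(\pi_1)\ll Q^{1/4}.
\]
The implied constants are $1$ if $F$ is non-archimedean.
\end{lemma}

\begin{proof}
Write $\pi_3=\chi_1\boxplus\chi_2$ and $\pi_2=\mu_1\boxplus\mu_2$. In the Steinberg case, let $\mu_1=\mu_2$ be the twisting character instead. Then $Q\gg\prod_{i,j}C(\pi_1\mu_i\chi_j)$, using \eqref{eq:artin} in the Steinberg case. Choose $(i,j)$ for which the factor is least, and twist away the unitary parts of $\mu_i$ and $\chi_j$.
\end{proof}

\subsection{Square-integrable representations}

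If $\pi_j$ is square-integrable modulo the center, then its formal degree $d_j$ satisfies $d_j\asymp T_j$ (see \cite[Remark 3]{Nel}). This includes non-split $B$, since with our measures the Jacquet--Langlands correspondence preserves formal degrees.

\begin{lemma}\label{lem:schur}
Suppose that $\ell\ne0$ and that $\pi_2$ is square-integrable. For each smooth unit vector $v_2$, we have $\sum_{v_3}h(v_2,v_3)=1/d_2$, the sum being over an orthonormal basis. If $\pi_3$ is also square-integrable, then for each smooth unit vector $v_3$,
\[
\int_Gh(v_2,gv_3)\,dg=\frac1{d_2d_3}\asymp\frac1D.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the Hilbert space tensor product of $\pi_1$ and $\pi_3$. Its smooth pure tensors have square-integrable matrix coefficients, because $\vartheta<1/4$. By the Plancherel theorem and Schur orthogonality,
\[
|\ell(v_1,v_2,v_3)|^2=d_2^{-1}\|E(v_1\otimes v_3)\|^2,
\]
where $E$ is the orthogonal projection onto the span of the images of $\bar v_2$ under equivariant maps $\bar\pi_2\to\Pi$. We have $E\ne0$, since $\ell\neq0$ and $v_2$ generates $\pi_2$. Hence $\ell(\cdot,v_2,\cdot)$ is a bounded functional on $\Pi$ of squared norm $1/d_2$. This is the first assertion. The second follows by applying Schur orthogonality in $\pi_3$ to each functional $\ell(v_1,v_2,\cdot)$.
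\end{proof}

When $B$ is not split, this proves Theorem~\ref{thm:local} with $X=1$. In all remaining local arguments, $B$ is split.

\subsection{Principal series}\label{sec:PS}

We realize $\pi_1$ and $\pi_2$ in their Whittaker models for $\bar\psi$ and $\psi$ respectively. We identify a vector $W$ with its Kirillov function $W(y):=W(a(y))$, and take $\|W\|^2=\int|W(y)|^2\,d^\times y$. For a character $\chi$, set
\[
b_\chi(W_1,W_2):=\int_{F^\times}W_1(y)W_2(y)\chi(y)|y|^{-1/2}\,d^\times y.
\]
Let $\mathcal I(\chi,\chi')$ denote the normalized induction, where $\omega_1\omega_2\chi\chi'=1$. For $f$ in this space write $f[z]:=f(\nb(z))$. In Bruhat coordinates, the Rankin--Selberg trilinear form is
\begin{equation}\label{eq:Psi}
\Psi(W_1,W_2,f):=\int_Ff[z]\,b_\chi(\nb(z)W_1,\nb(z)W_2)\,dz.
\end{equation}

Whenever $\pi_3$ is a principal series representation, we twist it to be $\mathcal I(\chi,\chi')$ with $\chi=|.|^\sigma$ and $0\le\sigma\le\vartheta$. Then $\nb(z_0)$ acts by translation, and
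\begin{equation}\label{eq:action}
(a(t)f)[z]=|t|^{1/2+\sigma}f[tz],\qquad
(n(x)f)[z]=\frac{(\chi'/\chi)(1+zx)}{|1+zx|}\,f\Bigl[\frac z{1+zx}\Bigr].
\end{equation}
If $\sigma=0$, we use the norm of $L^2(K)$, for the probability measure on $K$. If $\sigma>0$, then $\chi'=|.|^{-\sigma}$, and we give norm $1$ to the spherical vector $f_\sigma$ with $f_\sigma(1)=1$.

\begin{lemma}\label{lem:lin}
We have $|\ell|^2\asymp Q^{-\sigma/2}|\Psi|^2$. If $\sigma>0$ and $F$ is non-archimedean, then $Q^{1/4}$ is an integral power of $q$.
\end{lemma}

\begin{proof}
For $f'\in\mathcal I(\chi^{-1},\chi'^{-1})$, paired with $f$ by integration over $K$, we have
\[
\int_G\langle gW_1,W_1\rangle\langle gW_2,W_2\rangle(gf,f')\,dg=c_F\,\Psi(W_1,W_2,f)\,\Psi(\overline W_1,\overline W_2,f')
\]
with $c_F\asymp1$. This is \cite[Lemma 3.4.2]{MV}, continued analytically to the $\vartheta$-tempered range as in \cite[Proposition 2.11]{NPS}. It settles the case $\sigma=0$.

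Let $\sigma>0$, so that $\omega_1\omega_2=1$ and $Q\asymp C(\pi_1\times\pi_2)^2$. The forms $\ell$ and $\Psi$ are proportional, so it suffices to compare them at $f=f_\sigma$. Take $f'=f_{-\sigma}$ above, and use the functional equation \cite{Jac}
\[
\zeta_F(1-2s)\Psi(W_1,W_2,f_{-s})=\omega_2(-1)\gamma(\tfrac12+s,\pi_1\times\pi_2,\psi)\zeta_F(1+2s)\Psi(W_1,W_2,f_s).
\]
Since $3\vartheta<1/2$, the $\gamma$-factor at $s=\sigma$ has size $\asymp C(\pi_1\times\pi_2)^{-\sigma}$. This gives the first assertion.

For the second, take $s=0$ and $s=i\pi/\log q$. At these points $f_s=f_{-s}$, and $\Psi(\cdot,\cdot,f_s)\ne0$ because $f_s$ generates the induced representation. So the $\gamma$-factor equals $\omega_2(-1)$ at both. As $\pi_1\times\pi_2$ is self-dual, the ratio of these two values is $(-1)^{c(\pi_1\times\pi_2)}$. Hence $c(\pi_1\times\pi_2)$ is even.
\end{proof}

\section{The global argument}\label{sec:global}

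Here we prove Proposition~\ref{prop:global}, in the notation of \S\ref{sec:reduction}.

\subsection{Setup}

Let $G$ be the group $B^\times$ modulo its center, and give $[G]=G(\mathbf F)\backslash G(\mathbb A)$ its Tamagawa measure. This measure is a constant multiple of the product of our local measures, and the constant does not depend on $B$. We write $r$ for right translation. At $v\notin S$, we twist the actions on the $\pi_j$ by characters with trivial product so that all three become unramified. We twist the action on products $\varphi_2\varphi_3$ to match. These twists do not affect any of the $L$-functions below.

For $\pi=\pi_j$ we use the standard bounds
\begin{equation}\label{eq:Lbounds}
\begin{gathered}
L(1,\ad\pi)^{\pm1}\ll R^\eps,\qquad L(1+\eps,\pi\times\tilde\pi)\ll R^\eps,\\
L(\tfrac34,\pi\times\tilde\pi)\ll C(\pi\times\tilde\pi)^{1/8}R^\eps
\end{gathered}
\end{equation}
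from \cite{HL,BH,Li}, noting that $C(\pi\times\tilde\pi)\ll R^2$ by Lemma~\ref{lem:TQ}. Removing the Euler factors in $S$ changes these values, and $L$, by a factor $R^{O(\eps)}$. Ichino's formula \cite{Ich} then gives, for $g\in G_S$,
\begin{equation}\label{eq:ichino}
|L|\prod_{v\in S}h_v(\varphi_{2,v},g_v\varphi_{3,v})\ll R^\eps\sum_{\varphi_1}\Bigl|\int_{[G]}\varphi_1\cdot\varphi_2\cdot g\varphi_3\Bigr|^2,
\end{equation}
where $\varphi_1$ runs over an orthonormal family of standard vectors in $\pi_1$.

For $v\in S$, let $\Omega_v=K_v$ if $v$ is finite, and $\Omega_v=\{\|g\|\le2\}$ otherwise. Put $\Omega=\prod_v\Omega_v$ and $\mathcal V=\vol(\Omega)\ll R^\eps$. Let $\kappa=\mathcal V^{-1}1_\Omega$, and let $f$ be the characteristic function of $\prod_{v\in S}\{\|g\|\le4X_v\}$. The function $\kappa*f*\kappa$ is nonnegative, and it equals $1$ on $\prod_{v\in S}\{\|g\|\le X_v\}$.

\subsection{Smoothing}

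\begin{lemma}\label{lem:smooth}
For standard $\varphi\in\pi_j$, we have $\|r(\kappa)|\varphi|^2\|_2^2\ll R^\eps/\mathcal V$.
\end{lemma}

\begin{proof}
Put $\mathcal C=\Omega^2\prod_{v\notin S}K_v$. Since $|\varphi|^2$ is $K_v$-invariant for $v\notin S$, the left side is
\[
\ll\mathcal V^{-1}\int_{[G]}\int_{[G]}|\varphi(x)|^2|\varphi(y)|^2\mathcal N(x,y)\,dx\,dy,\qquad \mathcal N(x,y):=\#\bigl(G(\mathbf F)\cap x\mathcal Cy^{-1}\bigr).
\]

Suppose that $B$ is a division algebra. Cover the archimedean part of $\mathcal C$ by $O(1)$ right translates of a small neighborhood of the identity. If $x^{-1}\gamma_1y$ and $x^{-1}\gamma_2y$ fall in the same translate, put $\gamma=\gamma_1\gamma_2^{-1}$. Then $\operatorname{tr}(\gamma)^2/\operatorname{nr}(\gamma)-4$ is integral at every finite place and has absolute value less than $1$ at every infinite place. It therefore vanishes, which forces $\gamma=1$. Thus $\mathcal N\ll1$, and the lemma follows.

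Suppose that $B$ is split, so that $\mathcal C$ is a fixed compact set. Reduction theory gives $\mathcal N(x,y)\ll\min(\hgt x,\hgt y)$, where $\hgt\gg1$ is the usual height on $[G]$. It suffices to show that $\int|\varphi|^2\hgt^{3/4}\ll R^\eps$. The spherical Eisenstein series $E(\cdot,\frac34)$ equals $\hgt^{3/4}+O(\hgt^{1/4})$, so $\hgt^{3/4}\le2E(\cdot,\frac34)+O(1)$. Rankin--Selberg unfolding gives
\[
\int_{[G]}|\varphi|^2E(\cdot,\tfrac34)\ll R^\eps\,\frac{|L(\frac34,\pi_j\times\tilde\pi_j)|}{L(1,\ad\pi_j)}\prod_{v\in S}J_v(\tfrac34),
\]
where, for the unit Whittaker vector $W_v$ attached to $\varphi_v$,
\[
J_v(s):=\int_{K_v}\int_{\mathbf F_v^\times}|W_v(a(y)k)|^2|y|^{s-1}\,d^\times y\,dk.
\]
Nelson \cite[\S5.3]{Nel} has shown that $J_v(s)\ll C_v(\pi_j\times\tilde\pi_j)^{(s-1)/2}$ for $2\vartheta+\eps\le s\le1$, uniformly in the place and in the unit vector $W_v$. Together with \eqref{eq:Lbounds}, this completes the proof.
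\end{proof}

\subsection{Correlations}

Write $\Phi_g=\varphi_2\cdot g\varphi_3$. For $t\in B^\times(\mathbb A^S)$, let $\Xi_j(t)=\langle t\varphi_j,\varphi_j\rangle$ be the spherical function of $\pi_j$.

\begin{lemma}\label{lem:corr}
Uniformly in $t$,
\[
\int_{G_S}(\kappa*f*\kappa)(g)\,\langle t\Phi_g,\Phi_g\rangle\,dg\ll R^\eps\bigl(X|\Xi_2(t)\Xi_3(t)|+X^{1/2+\vartheta+\eps}\bigr).
\]
\end{lemma}

\begin{proof}
Put $U_j=r(\kappa)(t\varphi_j\cdot\bar\varphi_j)$. The left side is $\int_{[G]}U_2\cdot r(f)U_3$. From $2|t\varphi_j\cdot\bar\varphi_j|\le|t\varphi_j|^2+|\varphi_j|^2$ and Lemma~\ref{lem:smooth}, we get $\|U_j\|_2^2\ll R^\eps/\mathcal V$.

The infinite-dimensional constituents of $L^2([G])$ are $\vartheta$-tempered at every split place, so their spherical functions there are $O(\|g\|^{-1/2+\vartheta+\eps})$. Hence $r(f)$ has norm $\ll R^\eps\mathcal VX^{1/2+\vartheta+\eps}$ on the orthogonal complement of the characters. This accounts for the second term.

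A character $\chi$ contributes only if $\pi_2\otimes\chi\cong\pi_2$. There are at most four such $\chi$, and they are unramified outside $S$. For each of them,
\[
|\langle U_j,\chi\rangle|\le|\langle t\varphi_j,\chi\varphi_j\rangle|=|\Xi_j(t)\langle\varphi_j,\chi\varphi_j\rangle|\le|\Xi_j(t)|.
\]
Since $\|f\|_1\ll R^\eps X$, this accounts for the first term.
\end{proof}

\subsection{Amplification}

For $\p\notin S$ of norm $q$ and $i\in\{1,2\}$, let $A_{\p,i}$ be $q^{i/2}$ times the averaging operator over $\GL_2(\oo)a(\varpi^i)\GL_2(\oo)$. On a spherical vector with normalized Hecke eigenvalue $\lambda$ and central character $\omega$, these two operators act by
\[
\frac q{q+1}\lambda\qquad\text{and}\qquad\frac q{q+1}\lambda^2-\omega(\varpi).
\]
At least one of these numbers has absolute value $\gg1$.

Let $Z$ be a large constant multiple of $R^\eps X^\delta$. As $|S|\ll\log(2R)$, we can choose $i$, a set of $\gg Z/\log Z$ primes $\p\notin S$ with norms in $[Z,2Z]$, and numbers $c_\p$ of modulus $1$, such that $A=\sum_\p c_\p A_{\p,i}$ acts on every $\bar\varphi_1$ by the same scalar $\gg Z/\log Z$. By Bessel's inequality, the sum in \eqref{eq:ichino} is $\ll Z^{-2+\eps}\|A\Phi_g\|^2$. We expand this square, integrate against $\kappa*f*\kappa$, and apply Lemma~\ref{lem:corr}. Below we suppress factors $(RX)^\eps$.

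A diagonal term $\|A_{\p,i}\Phi_g\|^2$ is a combination, with bounded coefficients, of the numbers $q^m\langle a(\varpi^{2m})\Phi_g,\Phi_g\rangle$ for $0\le m\le i$. Since $\Xi_j(a(\varpi^{2m}))\ll q^{-m+2m\vartheta}$, the diagonal contributes $\ll ZX+Z^3X^{1/2+\vartheta}$.

A term with $\p\ne\p'$ equals $(qq')^{i/2}\langle t\Phi_g,\Phi_g\rangle$ up to a unit, with $t=a(\varpi^i)a(\varpi'^{\,i})^{-1}$. These terms contribute $\ll\Sigma^2X+Z^4X^{1/2+\vartheta}$, where
\[
\Sigma:=\sum_\p q^{-i/2}(1+|\lambda_2(\p)|)^i(1+|\lambda_3(\p)|)^i.
\]
If $i=1$, then $\Sigma\ll Z^{1/2}$ by Cauchy--Schwarz and the second bound in \eqref{eq:Lbounds}. If $i=2$, then $\Sigma\ll Z^{4\vartheta}\le Z^{1/2}$.

The left side of Proposition~\ref{prop:global} is therefore $\ll X/Z+Z^2X^{1/2+\vartheta}$. Since $3\delta=\frac12-\vartheta$, both terms are $\ll X^{1-\delta}$. \qed

\section{Non-archimedean places}\label{sec:finite}

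Let $F$ be non-archimedean. We must show that $\m(X)\gg1/D$ for some $X\ll R/D$. Let $R_0$ be the largest integral power of $q$ not exceeding $R$, so that $R_0\ge D$.

\subsection{Minimal subspaces}\label{sec:minimal}

Let $\pi$ be a twist-minimal supercuspidal representation, and write $c=c(\pi)=2e+\iota$ with $\iota\in\{0,1\}$. By \cite{Tun}, $c(\omega_\pi)\le e$, and $c(\pi\mu)=c$ whenever $c(\mu)\le e$. Let $V_m$ be the space of Kirillov functions supported on $|y|=q^m$ and invariant under $1+\p^e$. (These spaces underlie the minimal vectors of \cite{HNS}.)

By the $\GL_2\times\GL_1$ functional equation, $w$ sends $\mu(y)1_{|y|=q^m}$ to a multiple of $\omega_\pi\mu^{-1}(y)1_{|y|=q^{m'}}$, where $m'=c(\pi\mu^{-1})-m$. Hence $wV_m=V_{c-m}$. As $n(x)$ acts by $\psi(xy)$, we deduce:
\begin{enumerate}
\item[(a)] $n(\p^m)$ and $\nb(\p^{c-m})$ act trivially on $V_m$;
\item[(b)] $n(\p^{m-e})$, $\nb(\p^{e+\iota-m})$ and $a(\oo^\times)$ preserve $V_m$;
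\item[(c)] averaging over $\nb(\p^{c-m-1})$ annihilates $V_m$.
\end{enumerate}

Identify the standard apartment of the Bruhat--Tits tree with $\mathbb R$, so that $n(\p^j)$ and $\nb(\p^{-j})$ fix the vertex $j$. By (b) and the formula for $w$, the space $V_m$ is stable under the stabilizer of the point $m-c/2$. That point is a vertex if $\iota=0$, and the midpoint of an edge if $\iota=1$. Translating by $G$, we attach a space $V(x)$ to every point $x$ of the same kind.

For the Steinberg representation we put $c=1$, $e=0$, $\iota=1$, and let $V(x)$ be the line fixed by the Iwahori subgroup of the edge with midpoint $x$. Again write $V_m=V(m-\frac12)$. This representation is the space of locally constant functions on the boundary $\partial$ of the tree, modulo constants. The line $V(x)$ is spanned by the characteristic function of either of the two parts into which $x$ divides $\partial$. So (a) and (b) hold, and (c) becomes:
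\begin{enumerate}
\item[(c$'$)] averaging over $\nb(\p^{c-m-1})$ maps $V_m$ to $V_{m+1}$ and multiplies norms by $q^{-1}$.
\end{enumerate}
In both cases, \eqref{eq:T} says that $T=q^{e+\iota}=q^{(c+\iota)/2}$.

\subsection{An invariance property}

The conductor enters the supercuspidal cases through the next lemma.

\begin{lemma}\label{lem:key}
Let $\pi_2$ be twist-minimal and supercuspidal, with $e,\iota,V_m$ as above. Let $\chi,\chi'$ be characters with $\omega_1\omega_2\chi\chi'=1$. Put $\theta=\chi/\chi'$ and $c_\theta=\max(c(\theta),1)$. Let $n$ be an integer such that
\[
n+1\ge\iota+c_\theta,\qquad 2(n+1+e)>c(\pi_1\times\pi_2\chi).
\]
Then for all $W_1\in\pi_1$, $W_2\in V_e$ and $z\in\p^n$,
\[
b_\chi(\nb(z)W_1,\nb(z)W_2)=b_\chi(W_1,W_2).
\]
\end{lemma}

\begin{proof}
Denote the left side, for any $z\in F$, by $\phi_\chi(z)$. Let $\hat\phi_\chi$ be its Fourier transform, as a distribution. We first put the functional equation of \cite{Jac} in the form
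\begin{equation}\label{eq:FE}
\hat\phi_{\chi'}(\xi)=\pm\gamma(\tfrac12,\pi_1\times\pi_2\chi,\psi)\,\theta(\xi)\,\hat\phi_\chi(\xi)\qquad(\xi\ne0).
\end{equation}
Take $\Phi(u,v)=\int\Phi_1(r,v)\psi(ru)\,dr$ with $\Phi_1\in C_c^\infty(F^\times\times F^\times)$. In Bruhat coordinates, the zeta integral
\[
\int_{N\backslash\GL_2(F)}W_1(g)W_2(g)\Phi((0,1)g)\chi(\det g)|\det g|^{1/2}\,dg
\]
is a constant multiple of $\iint\Phi_1(r,v)\theta(v)\hat\phi_\chi(rv)\,dr\,dv$. The functional equation replaces $\chi$ by $\chi'$ and $\Phi$ by its symplectic Fourier transform. The latter change replaces $\Phi_1(r,v)$ by $\Phi_1(-v,-r)$. As $\Phi_1$ is arbitrary, \eqref{eq:FE} follows, with a sign that is unaffected by unramified twists.

For $z\in\p^\iota$, the vector $\nb(z)W_2$ lies in $V_e$, so it is supported on $|y|=q^e$. Replacing $(\chi,\chi')$ by $(\chi|.|^s,\chi'|.|^{-s})$ therefore multiplies $\phi_\chi$ and $\phi_{\chi'}$ on $\p^\iota$ by $q^{es}$ and $q^{-es}$. In particular, we may assume that $\chi$ is unitary.

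For $m>n$, let $\Delta_m$ and $\Delta_m^\theta$ be the Fourier multipliers given by $1_{|\xi|=q^m}$ and $\theta(\xi)1_{|\xi|=q^m}$. They are convolutions with functions supported in $\p^{m-c_\theta}\subseteq\p^\iota$. They thus act on functions on $\p^\iota$, where they have the same kernel. By \eqref{eq:FE}, we have on $\p^\iota$, for all $s$,
\[
\Delta_m\phi_{\chi'}=\pm q^{2(m+e)s}\,\gamma(\tfrac12+s,\pi_1\times\pi_2\chi,\psi)\,\Delta_m^\theta\phi_\chi .
\]
Suppose that $\Delta_m\phi_\chi$ is not identically zero on $\p^\iota$. Then the $\gamma$-factor is a constant multiple of $q^{-2(m+e)s}$. The two $L$-factors in it have their poles on opposite sides of $\Re(s)=0$, so both must be trivial. Hence $c(\pi_1\times\pi_2\chi)=2(m+e)$, contrary to hypothesis. Thus $\Delta_m\phi_\chi=0$ on $\p^\iota$ for every $m>n$, and $\phi_\chi$ is constant on $\p^n$.
\end{proof}

\subsection{One principal series}\label{sec:finitePS}

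Suppose that $\pi_3$ is a principal series representation, normalized as in \S\ref{sec:PS}. Define $f\in\pi_3$ by $f[z]=1_\oo(z)$. We first find $W_2$ of norm $\asymp1$ and $\alpha,t\in F^\times$ such that
\begin{equation}\label{eq:goal}
|\alpha t|=R_0/T_2,\qquad h(W_2,\nb(z)a(t)f)\gg1/R_0\quad\text{for }|z|\le|\alpha|.
\end{equation}
By Lemma~\ref{lem:lin}, we have $R_0\ge Q^{1/4}$ when $\sigma>0$. So it suffices to find, for each such $z$, a vector $W_1$ of norm $\asymp1$ with
\begin{equation}\label{eq:goal2}
|\Psi(W_1,\nb(-z)W_2,a(t)f)|\gg R_0^{\sigma-1/2}.
\end{equation}

If $\pi_2$ is not supercuspidal, twist as in Lemma~\ref{lem:twist}. Take $|\alpha|=1/T_2$ and $|t|=R_0$, and let $W_1,W_2$ be the newvectors with $W_j(1)=1$. Then $W_2$ is fixed by $\nb(z)$ for $|z|\le|\alpha|$, and both vectors are fixed by $\nb(z)$ for $|z|\le1/|t|$. So the left side of \eqref{eq:goal2} is $R_0^{\sigma-1/2}|b_\chi(W_1,W_2)|$. Write $L(s,\pi_j)=\prod_{i=1,2}(1-\alpha_{j,i}q^{-s})^{-1}$, allowing zero parameters, and put $x=q^{-1/2-\sigma}$. Then
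\[
b_\chi(W_1,W_2)=\vol(\oo^\times)\,\frac{1-x^2\prod_{j,i}\alpha_{j,i}}{\prod_{i,i'}(1-x\alpha_{1,i}\alpha_{2,i'})},
\]
which has absolute value $\asymp1$.

If $\pi_2$ is supercuspidal, twist it to be minimal, and let $W_2\in V_e$ be a unit vector. Take $|\alpha|=q^{-\iota}$ and $|t|=q^n$, where $q^{n+e}=R_0$. We have $R_0\ge D=q^{e+\iota+c(\theta)}$ and $qR_0>Q^{1/4}=C(\pi_1\times\pi_2\chi)^{1/2}$, so Lemma~\ref{lem:key} applies. Let $W_1$ have Kirillov function conjugate to that of $\nb(-z)W_2\in V_e$. Then the left side of \eqref{eq:goal2} is $(|t|q^e)^{\sigma-1/2}$. This proves \eqref{eq:goal}.

We now apply Lemma~\ref{lem:box} with $|\beta|=|t|/T_3$, so that $|\alpha\beta|=R_0/D\ge1$. If $T_3>1$, then by \eqref{eq:action} the vector $a(t)f$ is fixed by $n(x)a(u)$ for $|x|\le|\beta|$ and $u\in\oo^\times$. Hence $\m(X)\gg|\alpha\beta|/R_0=1/D$, with $X\ll R_0/D$.

If $T_3=1$, let $f^\circ$ be the spherical vector with $f^\circ(1)=1$. Evaluation at $\nb(z)$ shows that
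\[
\bigl(1-q^{-1}(\chi/\chi')(\varpi)\bigr)f=f^\circ-q^{-1/2}\chi'(\varpi)^{-1}a(\varpi)f^\circ .
\]
Since $|\chi'(\varpi)|\ge1$, it follows that
\[
h(W_2,\nb(z)a(t)f)\ll h(W_2,\nb(z)a(t)f^\circ)+q^{-1}h(W_2,\nb(z)a(t\varpi)f^\circ).
\]
The vectors $a(t)f^\circ$ and $a(t\varpi)f^\circ$ are fixed by $a(\oo^\times)$, and by $n(x)$ for $|x|\le|\beta|$ and $|x|\le|\beta|/q$ respectively. Applying Lemma~\ref{lem:box} to each and adding, we again get $\m(X)\gg1/D$.

\subsection{Two square-integrable representations}\label{sec:finiteDS}

It remains to treat square-integrable $\pi_2$ and $\pi_3$. Twist each to be either a twist-minimal supercuspidal or the Steinberg representation. Write $c_j=2e_j+\iota_j$ and $V^{(j)}$ for the data of \S\ref{sec:minimal}, and order the two so that $c_2\ge c_3$. For points $x_2,x_3$ of the appropriate kinds at distance $d$, put
\[
H(d):=\sum_{v_2,v_3}h(v_2,v_3),
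\]
summed over orthonormal bases of $V^{(2)}(x_2)$ and $V^{(3)}(x_3)$. This depends only on $d$, because $G$ is transitive on such pairs of points. Let $\mathcal H(d)$ be $H(d)$ times the number of points $x_3$ at distance $d$ from a given $x_2$.

Choose $u_0\ge0$ so that every two-dimensional parameter restricts to a sum of characters on $I^{u_0+}$. If $q$ is odd, we take $u_0=0$, since wild inertia then acts through a group of odd order. If $q$ is even, such a $u_0$ exists because each parameter becomes reducible over one of the finitely many extensions of degree at most $24$. As $\mathbf F$ has finitely many dyadic places, $q^{u_0}\ll1$. Set
\[
d_0:=\max\Bigl(\frac{\iota_3}2+2u_0,\ \frac{\log_qQ}4-\frac{c_2+c_3}2\Bigr).
\]

\begin{proposition}\label{prop:support}
We have $\sum_d\mathcal H(d)\ll\sum_{d\le d_0}\mathcal H(d)$.
\end{proposition}

Granting this, Lemma~\ref{lem:schur} gives basis vectors $v_2,v_3$ for which the integral of $h(v_2,gv_3)$ over $\{g:\operatorname{dist}(x_2,gx_3)\le d_0\}$ is $\gg1/D$. For each such $g$, there are vertices $y_j$ at distance $\iota_j/2$ from $x_j$ with
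\[
q^{\operatorname{dist}(y_2,gy_3)}\le X:=\max\bigl(1,q^{d_0-(\iota_2+\iota_3)/2}\bigr)\ll R/D.
\]
There are at most four pairs $(y_2,y_3)$, so one of them accounts for a quarter of the integral. Translating each $v_j$ so that $y_j$ becomes the vertex $0$, we obtain $\m(X)\gg1/D$, as required.

To prove the proposition, we first compare two conductors.

\begin{lemma}\label{lem:compare}
Suppose that $\pi_2$ is supercuspidal and that $c(\chi)\le e_3$. Then
\[
c(\pi_1\times\pi_2\chi)\le c_2+c_3+2d_0.
\]
\end{lemma}

\begin{proof}
The breaks of $\rho_3$, $\chi$ and $\omega_3$ are at most $s_3:=\max(0,c_3/2-1)$. Let $\rho=\rho_1\otimes\rho_2\otimes\chi$. If all breaks of $\rho$ exceed $s_3$, then $\rho\otimes\rho_3\otimes\chi^{-1}$ has the same breaks with doubled multiplicity. In that case $c(\rho)=\frac12\log_qQ$, and we are done.

Otherwise put $u=\max(s_3,u_0)$. On $I^{u+}$ write $\rho_j=\alpha_j\oplus\beta_j$ for $j=1,2$. There $\chi=1$ and $\alpha_1\beta_1\alpha_2\beta_2=1$. Since $\rho$ has a fixed vector, we may assume that $\alpha_1\alpha_2=1$, and then $\beta_1\beta_2=1$. So $\rho\cong\tilde\rho_2\otimes\rho_2$ on $I^{u+}$. Two of its breaks are at most $u$, and the other two are at most $\max(u,c_2/2-1)$. By \eqref{eq:artin}, $c(\rho)\le c_2+c_3+\iota_3+4u_0$.
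\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support} when $\pi_2$ is supercuspidal]
Abbreviate $e=e_2$ and $\iota=\iota_2$, and let $d>d_0$. Place the points at $x_2=-\iota/2$ and $x_3=x_2-d$. The attached spaces are $V^{(2)}_e$ and $V^{(3)}_m$, with $m=(c_3-\iota)/2-d$. Put $n=c_3-m-1$. Using $d\ge\frac12$ and $c_2\ge c_3$, we find
\begin{equation}\label{eq:numerics}
m<e,\qquad n\ge m+\iota,\qquad n+1\ge\iota+\lceil c_3/2\rceil,\qquad 2(n+1+e)=c_2+c_3+2d.
\end{equation}
We claim that for all $W_1\in\pi_1$, $W_2\in V^{(2)}_e$, $v_3\in V^{(3)}_m$ and $z\in\p^n$,
\begin{equation}\label{eq:claim}
\ell(\nb(z)W_1,\nb(z)W_2,v_3)=\ell(W_1,W_2,v_3).
\end{equation}
We may assume that $a(\oo^\times)$ acts on $v_3$ by a unitary character $\chi$, which we extend to $F^\times$. Then $c(\chi)\le e_3$. Put $U=1+\p^{e-m}$.

The first step is to express $\ell(\cdot,\cdot,v_3)$ in terms of $b_\chi$. This bilinear form is invariant under $n(\p^m)$. It therefore pairs two Kirillov functions only through their restrictions to one and the same coset of $\p^{-m}$. On the set $|y|=q^e$, which contains the support of $W_2$, those cosets are the cosets of $U$.

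For a character $\mu$ of $\oo^\times$, put $E_\mu(y)=\mu(\varpi^ey)1_{|y|=q^e}$. Equivariance under $a(\oo^\times)$ shows that $\ell(E_{\mu'},E_\mu,v_3)=0$ unless $\mu'\mu\chi=1$ on $\oo^\times$. By the previous paragraph, the value for $\mu'=(\mu\chi)^{-1}$ depends only on $\mu|_U$. On the finite set $\{\mu:c(\mu)\le e\}$, every function of $\mu|_U$ is a linear combination of the functions $\mu\mapsto\mu(u)$ with $u\in U$. We conclude that, for finitely many scalars $\lambda_u$,
\begin{equation}\label{eq:expansion}
\ell(W_1,W_2,v_3)=\sum_{u\in U}\lambda_u\,b_\chi(W_1,a(u)W_2)\qquad(W_1\in\pi_1,\ W_2\in V^{(2)}_e).
\end{equation}

Now let $z\in\p^n$ and $u\in U$. By \eqref{eq:numerics}, $\nb(z)$ preserves $V^{(2)}_e$, and $z/u-z\in\p^{n+e-m}\subseteq\p^{e+\iota}$. By (a), it follows that
\[
a(u)\nb(z)W_2=\nb(z/u)a(u)W_2=\nb(z)a(u)W_2.
\]
Lemma~\ref{lem:key} applies with $\chi'=\omega_3\chi^{-1}$: we have $c_\theta\le\lceil c_3/2\rceil$, and its two hypotheses follow from \eqref{eq:numerics} and Lemma~\ref{lem:compare}. So each term of \eqref{eq:expansion} is unchanged when $W_1$ and $W_2$ are translated by $\nb(z)$. This proves \eqref{eq:claim}.

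By \eqref{eq:claim} and the invariance of $\ell$, we may replace $v_3$ by its average over $\nb(\p^n)$. If $\pi_3$ is supercuspidal, then (c) gives $H(d)=0$ for all $d>d_0$. If $\pi_3$ is Steinberg, then $d_0\ge\frac12$, and (c$'$) gives $H(d)=q^{-2}H(d-1)$ for all $d>d_0$. Hence $\mathcal H(d)=q^{-1}\mathcal H(d-1)$, with an extra factor $2$ if $d=1$. Summing the geometric series completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support} when $\pi_2$ and $\pi_3$ are Steinberg]
Here $\omega_1=1$. Put $c_1=c(\pi_1)$. By \eqref{eq:artin}, $Q\ge q^{4c_1}$, so $d_0\ge\max(0,c_1-1)$.

The complement of the diagonal in $\partial\times\partial$ is $G/A$, where $A$ is the diagonal torus. Up to scalars, the only $A$-invariant functional on $\pi_1$ is $\Lambda(W)=\int W(y)\,d^\times y$ \cite{Wal}. By Frobenius reciprocity, the pullback of $\ell$ to $\pi_1\otimes C_c^\infty(G/A)$ is a constant multiple of
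\[
W\otimes\phi\longmapsto\int_{G/A}\phi(g)\Lambda(g^{-1}W)\,dg.
\]
Two edges whose midpoints are at distance $d$ span a segment of length $d+1$. Their vectors are represented by the characteristic functions of the disjoint parts of $\partial$ lying beyond the two ends of that segment. The product of these parts is one orbit of a conjugate of $K_0(\p^{d+1})$, and its volume is proportional to $q^{-d}$. Hence $\mathcal H(d)\asymp c\,q^{-d}\Lambda_d^2$, where $c$ does not depend on $d$, and $\Lambda_d$ is the norm of $\Lambda$ on the $K_0(\p^{d+1})$-fixed vectors.

By newvector theory, those vectors have Mellin transforms $L(\frac12+s,\pi_1)p(q^{-s})$, with $p$ any polynomial of degree at most $d+1-c_1$. The $L$-factor has size $\asymp1$ on $\Re(s)=0$, so $\Lambda_d^2\asymp\max(0,d+2-c_1)$. The single term $d=\max(0,c_1-1)$ therefore carries a positive proportion of $\sum_d\mathcal H(d)$.
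\end{proof}

\section{Archimedean places}\label{sec:infinite}

Let $F$ be $\mathbb R$ or $\mathbb C$, and put $\tau=1/[F:\mathbb R]$. Fix a nonzero smooth function $\phi_0\ge0$ on $F$, supported in $|z|\le1$. When $\pi_3$ is a principal series representation, define $f\in\pi_3$ by $f[z]=\phi_0(z)$, so that $\|f\|\ll1$. By \eqref{eq:action}, for small $\eta>0$,
\begin{equation}\label{eq:bump}
(n(x)a(u)f)[z]=\phi_0(z)+O(\eta^\tau1_{|z|\le2})\qquad\text{if }|x|\le\eta/T_3,\ |u-1|\le\eta.
\end{equation}

\subsection{Two principal series}\label{sec:infPS}

Suppose that $\pi_2$ and $\pi_3$ are principal series representations, twisted as in Lemma~\ref{lem:twist}. Put $\eta=\eta_0R^{-\eps}$, with $\eta_0$ a small constant. Fix a nonzero $\phi\ge0$ in $C_c^\infty(F^\times)$. For $j=1,2$, let $W_j\in\pi_j$ have Kirillov function $\phi$. Such vectors serve as substitutes for newvectors, as in \cite[\S3.7]{MV}.

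\begin{lemma}\label{lem:newvector}
For $j=1,2$ and $|z|\ll\eta/C(\pi_j)$,
\[
\int_{F^\times}|(\nb(z)W_j)(y)-\phi(y)|^2\,|y|^{\sigma-1/2}\,d^\times y\ll\eta_0^{2\tau}.
\]
\end{lemma}

\begin{proof}
Let $F=\mathbb R$, and let $(p_1,p_2)$ be the infinitesimal character of $\pi_j$. By the Casimir equation, the Lie algebra of $\nb(F)$ acts on Kirillov functions by multiples of
\[
y^{-1}(y\partial_y-\tfrac12-p_1)(y\partial_y-\tfrac12-p_2).
\]
For $F=\mathbb C$, it acts by combinations of the holomorphic and antiholomorphic versions of this operator. In both cases $(1+|p_1|)(1+|p_2|)\asymp C(\pi_j)^\tau$.

Write $\nb(z)=\exp Z$. Then $Z^iW_j$ is supported in the support of $\phi$, and each of its derivatives is $O_i(\eta^{i\tau})$. Expand $\exp(Z)W_j$ to order $J$ by Taylor's formula. The terms with $1\le i<J$ are acceptable. Any fixed Sobolev norm $\mathcal S$ of the remainder is $O_J(\eta^{J\tau}R^{O(1)})$, where the exponent of $R$ is independent of $J$. For suitable $\mathcal S$, \cite[\S3.2.3]{MV} gives
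\[
W(y)\ll\mathcal S(W)\min(|y|^{1/3},|y|^{-1}).
\]
So the remainder is acceptable once $J$ is large in terms of $\eps$.
\end{proof}

Take $|t|=R/\eta$. For $|z|\le\eta/T_2$ and $x,u$ as in \eqref{eq:bump}, formula \eqref{eq:Psi} and Lemma~\ref{lem:newvector} give
\[
\Psi\bigl(W_1,\nb(-z)W_2,a(t)n(x)a(u)f\bigr)=|t|^{\sigma-1/2}\Bigl(b_\chi(\phi,\phi)\int_F\phi_0+O(\eta_0^\tau)\Bigr).
\]
For $\eta_0$ small enough, the bracket is $\gg1$. By Lemma~\ref{lem:lin},
\[
h\bigl(W_2,\nb(z)n(tx)a(u)a(t)f\bigr)\gg Q^{-\sigma/2}|t|^{2\sigma-1}\ge|t|^{-1}.
\]
Apply Lemma~\ref{lem:box} with $|\alpha|=1/T_2$ and $|\beta|=|t|/T_3$. We obtain $\m(X)\gg\eta^3/D$ with $X\ll R/(\eta D)$, as required.

\subsection{Discrete series}\label{sec:infDS}

Now let $F=\mathbb R$, and let $\pi_2$ be a discrete series representation of weight $k\ge2$. Let $v_2$ be a unit vector of weight $k$. Let $e_n\in\pi_3$ be unit vectors of weight $n$, and put $h_n=h(v_2,e_n)$, with $h_n=0$ if the weight $n$ does not occur. Distinct weights of $\pi_3$ pair with distinct weights of $\pi_1$, so
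\begin{equation}\label{eq:weights}
h(v_2,v)=\sum_nh_n|\langle v,e_n\rangle|^2 .
\end{equation}

\begin{lemma}\label{lem:weights}
There is $Y$ with $T_3\ll Y\ll R/T_2$ and $\sum_{|n|\le Y}h_n\gg1/T_2$.
\end{lemma}

\begin{proof}
The lowering operator $\mathsf L$ kills $v_2$. On a unit vector of weight $n$ in $\pi_j$, its image has squared norm $\frac14((n-1)^2-\nu_j^2)$. The identity $\ell(\mathsf Lv_1,v_2,v_3)=-\ell(v_1,v_2,\mathsf Lv_3)$ therefore gives, for all integers $x$,
\[
\bigl((x+k)^2-\nu_1^2\bigr)h_{x+1}=(x^2-\nu_3^2)\,h_{x-1}.
\]
The two coefficients differ by $2k(x-x_0)$, where $x_0=(\nu_1^2-\nu_3^2-k^2)/(2k)$.

Put $Y_0=\max(1,|\nu_3|,|x_0|)$. For $|x|\ge4Y_0$, we have $0<x^2-\nu_3^2\le\frac{17}{16}x^2$ and $2k|x-x_0|\ge3|x|$. Hence
\[
h_{x+1}\le\Bigl(1+\frac5{2x}\Bigr)^{-1}h_{x-1}\quad(x\ge4Y_0),\qquad
h_{x-1}\le\Bigl(1-\frac5{2|x|}\Bigr)h_{x+1}\quad(x\le-4Y_0).
\]
So on each tail, within the relevant parity class, $h_{n'}\ll|n/n'|^{5/4}h_n$ for $|n'|\ge|n|\ge4Y_0$. With $Y=10Y_0$, it follows from Lemma~\ref{lem:schur} that $\sum_{|n|\le Y}h_n\gg\sum_nh_n\gg1/T_2$.

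Finally, \eqref{eq:archQ} gives
\[
\bigl|(\nu_1^2-\nu_2^2-\nu_3^2)^2-4\nu_2^2\nu_3^2\bigr|=\prod_{\pm,\pm}|\nu_1\pm\nu_2\pm\nu_3|\ll Q^{1/2}.
\]
Thus $k|x_0|\ll Q^{1/4}+T_2T_3\ll R$, and $Y\ll R/T_2$.
\end{proof}

Suppose first that $\pi_3$ is a principal series representation. Let $\eta$ be a small constant, put $t=Y/\eta$, and let $v=\nb(z_0)a(t)n(x)a(u)f$, with $|z_0|\le1$ and $x,u$ as in \eqref{eq:bump}. The $n$th Fourier coefficient of $v$ on $\SO(2)$ is the integral of $v[z]$ against a weight vector of the dual induced representation. On $|z|\le2$, that weight vector has size $\asymp1$ and logarithmic derivative $O(|n|+T_3)$. So for each weight $|n|\le Y$, the coefficient has size $\asymp t^{\sigma-1/2}$.

The vector of $\pi_3$ that restricts to the $n$th character of $\SO(2)$ has squared norm $\asymp(1+|n|)^{-2\sigma}\gg t^{-2\sigma}$. Hence $|\langle v,e_n\rangle|^2\gg1/t$. By \eqref{eq:weights} and Lemma~\ref{lem:weights}, $h(v_2,v)\gg1/(tT_2)$. Lemma~\ref{lem:box}, with $\alpha=1$ and $\beta=t/T_3$, now gives $\m(X)\gg1/D$ with $X\ll Y/T_3\ll R/D$.

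Suppose finally that $\pi_3$ is a discrete series representation of weight $l\ge2$, so that $T_3\asymp l$. Weights of one sign carry at least half of the sum in Lemma~\ref{lem:weights}. Take $v_3=e_{\pm l}$ with that sign. For $g\in\SL_2(\mathbb R)$ and $j\ge0$, the disc model gives
\[
|\langle gv_3,e_{\pm(l+2j)}\rangle|^2=\binom{l+j-1}{j}s^l(1-s)^j,\qquad s:=\frac{4\|g\|}{(1+\|g\|)^2}\le\frac4{\|g\|}.
\]
Haar measure pushes forward to a multiple of $s^{-2}\,ds$. The integral of this squared matrix coefficient is $\asymp1/l$. After normalization, $s$ follows a beta distribution with mean $(l-1)/(l+j)$ and second moment at most twice the square of the mean. By the Paley--Zygmund inequality, $s$ exceeds half its mean with probability at least $1/8$. So for some $X\ll Y/l\ll R/D$,
\[
\int_{\|g\|\le X}|\langle gv_3,e_{\pm(l+2j)}\rangle|^2\,dg\gg1/l\qquad\text{whenever }l+2j\le Y.
\]
By \eqref{eq:weights}, $\m(X)\gg1/D$.

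\subsection{Conclusion}

Lemma~\ref{lem:schur} treats non-split $B$. For split $B$, up to interchanging $\pi_2$ and $\pi_3$, the cases in \S\ref{sec:finitePS} and \S\ref{sec:finiteDS} cover the finite places, and those in \S\ref{sec:infPS} and \S\ref{sec:infDS} cover the infinite places. This proves Theorem~\ref{thm:local}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
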